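\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathscr P}
\newcommand{\DD}{\mathscr D}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Entropy and filling radius]{Entropy of partitions of unity and
local filling radius inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
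We prove that a simplicial $n$-cycle in which every vertex lies in fewer
than $n^{n/2}$ top-dimensional simplices has filling radius bounded
independently of its size. The coefficient group is arbitrary. Every
triangulation of a closed aspherical manifold, orientable or not, has a
vertex lying in at least $n^{n/2}$ facets, and this is optimal up to a
factor $C^n$. Every nonzero $n$-dimensional homology class of a
torsion-free group requires at least $n^{n/2}/(n+1)$ simplices. These
statements follow from an inequality with sharp constant between the
entropy and the Fisher volume of a partition of unity, which we prove by
Morse theory on the space of probability measures.
\end{abstract}

\maketitle
\tableofcontents

The purpose of this paper is to bound the filling radius of a cycle by
inspecting one vertex at a time. Nothing is assumed about its volume or
about the growth of its balls. The method treats integer and modulo~$p$
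coefficients together.

\section{Some history}

Gromov \cite{Gr} proved that a closed Riemannian $n$-manifold satisfies
\begin{equation}\label{gromov}
{\rm Fillrad}\le C_n\,{\rm Vol}^{1/n},\qquad
{\rm Sys}\le 6\,{\rm Fillrad},
\end{equation}
the second inequality being valid for \emph{essential} manifolds. These
are the manifolds whose fundamental class, over $\Z$ or $\Z_2$, has
nonzero image in the homology of the fundamental group. Wenger \cite{We}
simplified the underlying isoperimetric argument. Ambrosio and Katz
\cite{AK} proved the first inequality for metric currents modulo~$p$, by
applying the Ekeland principle to fillings. Their paper is our starting
point.

It has since become clear that the cause of a small filling radius is
local. Guth \cite{Gu} showed that it is enough for all balls of one radius
$R$ to have volume less than $c_nR^n$. This was extended and simplified in
\cite{LLNR,Pa}, and Nabutovsky \cite{Na} obtained constants $C_n$ of
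linear growth. The infinitesimal counterpart of Guth's hypothesis is
positive scalar curvature, which was recently shown to imply rational
inessentiality \cite{O1}.

We use several older ideas. Mapping a cycle to probability measures is
Gromov's smoothing technique \cite{Gr2}. Measuring the image in the
Hilbert sphere is due to Besson, Courtois and Gallot \cite{BCG}, and such
maps are also central in \cite{O2}. The Euclidean prototypes of our sharp
inequality are those of Stam \cite{St} and Efroimovich \cite{Ef}. Our
second variation estimate was suggested by the behaviour of entropy and
variance along a martingale of measures, as in Eldan's stochastic
localization \cite{El}. The topological step is the bumping method of
Andreotti and Grauert \cite{AG}.

\section{Gromov's inequalities for triangulations}

The inequalities \eqref{gromov} have combinatorial versions, in which
volume is replaced by the number of facets \cite{CHM,KLM} or of vertices
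\cite{AvK}. Like their local refinements, they count everything within a
distance comparable to the filling radius or the systole.

One may ask for more. A triangulated surface with at most five triangles
at each vertex is positively curved, and therefore small. What replaces
the number five in dimension $n$? A bound on the number of facets at a
vertex allows balls to grow exponentially, so it does not imply the
hypothesis of Guth's theorem.

Two classical estimates suggest different answers. The Borsuk--Ulam
theorem gives exponential lower bounds for numbers of facets, as in the
work of B\'ar\'any and Lov\'asz \cite{BL}. In the presence of a linear
structure, Hadamard's determinant inequality gives much more. For
instance, a dissection of the cube into simplices spanned by its vertices
has at least $(n+1)^{(n-1)/2}$ members \cite{Gl}. We show that the second
order of magnitude is the right one, although in our setting there is no
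linear structure.

\section{Summary of main results}

Throughout, $n\ge1$ and $G$ is any abelian group, for instance $\Z$ or
$\Z_p$. Set
\[
R(\kappa)=1+\sqrt n\Bigl(\frac1{\sqrt{1-\kappa}}-1\Bigr),
\qquad 0\le\kappa<1 .
\]

\begin{definition}
Let $z$ be a finite simplicial $n$-cycle with coefficients in $G$. Its
\emph{degree} $\Delta$ is the largest number of its $n$-simplices having a
common vertex. Its \emph{filling radius} $r(z)$ is the infimum of the
numbers $r$ with the following property. Whenever the support of $z$ is
mapped to a normed space, affinely on simplices and with edges of length
at most $1$, the image cycle bounds in the $r$-neighbourhood of the images
of the vertices.
\end{definition}

\begin{theorem}\label{tdeg}
If $\Delta<n^{n/2}$, then $r(z)\le R(\Delta^{2/n}/n)$.
\end{theorem}

For example, $\Delta\le(3n/4)^{n/2}$ implies $r(z)\le1+\sqrt n$.

\begin{theorem}\label{tsys}
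Let $M$ be a triangulated closed essential $n$-manifold of degree
$\Delta$.
\begin{itemize}
\item[(i)] If every noncontractible edge loop has length at least $L>6$,
then
\[
\Delta\ge\Bigl(\frac{n(L-6)}{L-6+6\sqrt n}\Bigr)^{n/2}.
\]
\item[(ii)] If $\pi_1(M)$ is torsion-free, in particular if $M$ is
aspherical, then $\Delta\ge n^{n/2}$.
\end{itemize}
Moreover, if $\Gamma$ is any torsion-free group, a singular cycle
representing a nonzero class in $H_n(B\Gamma;G)$ involves at least
$n^{n/2}/(n+1)$ distinct simplices.
\end{theorem}

\begin{proposition}\label{popt}
The $n$-torus has triangulations of degree at most $(Cn)^{n/2}$, with $C$
absolute, in which the shortest noncontractible edge loop is arbitrarily
long.
\end{proposition}

We do not determine the exact threshold between $n^{n/2}$ and
$(Cn)^{n/2}$. We do determine it for the analytic quantity behind these
results, which we now define.

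Let $X$ be a connected, locally finite complex obtained by gluing
$n$-simplices affinely along faces. Suppose that each closed $n$-simplex
carries a smooth Riemannian metric $g$; no compatibility along faces is
required. For a countable set $V$, a probability vector $m\in\Prob(V)$
and a bounded function $u$ on $V$, write
\[
\Ent(m)=-\sum_vm_v\log m_v,\qquad
\Var_m(u)=\sum_vm_vu_v^2-(m\cdot u)^2 .
\]
A \emph{partition of unity} is a continuous map $q:X\to\Prob(V)$ which on
each closed simplex is smooth and has finitely many nonzero components.
We always assume that $g$ dominates the Fisher metric of $q$, that is,
\begin{equation}\label{fisher}
|d(q\cdot u)|_g^2(x)\le\Var_{q(x)}(u)\qquad\text{for all $x$ and $u$.}
\end{equation}

\begin{definition}
The \emph{density} of $(q,g)$ is
\[
\Theta=(2\pi e)^{-n/2}\,\sup_{v\in V}\int_Xq_v\,e^{\Ent(q)}\,d\vol_g .
\]
\end{definition}

When $(V,d)$ is a metric space, let $\DD(m)=\sum_{v,w}d(v,w)m_vm_w$.

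\begin{theorem}\label{tfin}
Let $X$ be compact and let $V$ be a finite metric space. Suppose that the
support of each $q(x)$ has diameter at most $1$ and that $\Theta<1$. Then,
for every $D>R(\Theta^{2/n})$, the map
\[
q:X\to\{m\in\Prob(V):\DD(m)<D\}
\]
induces zero on $H_n(\,\cdot\,;G)$.
\end{theorem}

\begin{theorem}\label{tequi}
Let a torsion-free group $\Gamma$ act freely on $X$ and on $V$, with
finitely many orbits of simplices and of points of $V$. Suppose that $g$
is invariant and $q$ is equivariant. If the classifying map
$H_n(X/\Gamma;G)\to H_n(B\Gamma;G)$ is nonzero, then $\Theta\ge1$. The
constant $1$ is best possible in every dimension.
\end{theorem}

\begin{remark}
The proof replaces each point of $X$ by a small Gaussian measure. These
measures satisfy a lower bound on an entropy in terms of a maximal
correlation coefficient. Entropy is concave in every direction, whereas
the variance of one function is concave in only one. Because of this, the
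set of measures satisfying the bound is defined by a function with at most
$n$ nonconvex directions, and the $n$-cycles of $X$ die in it. When
$\Theta<1$, the set can be chosen to consist of measures of bounded size.
\end{remark}

\section{Filling radius and systole}

We first deduce the combinatorial statements from Theorems~\ref{tfin}
and~\ref{tequi}.

\begin{lemma}\label{lsimplex}
Let $V$ be the vertex set of $X$. Suppose that at most $\Delta$ corners of
$n$-simplices meet at any vertex. Then there is a pair $(q,g)$, invariant
under the automorphisms of $X$, such that $q(x)$ is supported on the
vertices of the smallest simplex containing $x$ and
$\Theta\le\Delta/n^{n/2}$.
\end{lemma}

\begin{proof}
Project each simplex radially onto the positive orthant of the unit sphere
$S^n$, with coordinates $s_0,\dots,s_n$. Let $g$ be four times the round
metric, and let $q$ put mass $s_i^2$ at the $i$-th vertex. With
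$\bar u=q\cdot u$ we have $d(q\cdot u)=2\sum s_i(u_i-\bar u)\,ds_i$, so
\eqref{fisher} follows from Cauchy--Schwarz.

We have $e^{\Ent(q)}\le n+1$, and $s_i^2$ has average $1/(n+1)$. Each
corner therefore contributes to $\int q_ve^{\Ent(q)}$ at most the
$g$-volume of the simplex, which is
\[
\frac{\pi^{(n+1)/2}}{\Gamma(\frac{n+1}2)}\le\Bigl(\frac{2\pi e}n\Bigr)^{n/2}.
\]
Here we used the bound $\Gamma(t+\frac12)\ge\sqrt\pi\,(t/e)^t$ for Euler's
function. It is an equality at $t=0$, and it follows for $t>0$ from
$(\log\Gamma)'(t+\frac12)>\log t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tdeg}]
We may assume that the support $X$ of $z$ is connected. Give $V$ the edge
path distance, and let $i$ be a map to a normed space as in the definition
of $r(z)$. Put $b(m)=\sum m_wi(w)$. Since
\[
\sum_vm_v\|b(m)-i(v)\|\le\DD(m),
\]
the map $b$ sends $\{\DD<D\}$ into the $D$-neighbourhood of $i(V)$. For
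$q$ as in Lemma~\ref{lsimplex}, the maps $b\circ q$ and $i$ are homotopic
within $i(X)$, which lies in that neighbourhood when $D>1$. Now apply
Theorem~\ref{tfin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tsys}]
For (i) we may assume $\kappa=\Delta^{2/n}/n<1$. We show that
$L\le6R(\kappa)$ by Gromov's extension argument, which is recalled in
\cite[\S4]{AK}. Suppose that $R(\kappa)<D\le L/6$. Let $Y\supset M$ be the
complex whose simplices are the subsets of $V$ of diameter less than $2D$.
Send each edge of $Y$ to a shortest edge path in $M$. The boundary of each
triangle becomes a loop of length less than $L$, so the classifying map of
$M$ extends to $Y$.

The open sets $U_v=\{m:\sum_wm_wd(v,w)<D\}$ cover $\{\DD<D\}$, and their
nerve lies in $Y$. This gives a map $\{\DD<D\}\to Y$. If $x$ lies in a
simplex $\sigma$ and $q(x)\in U_v$, then every vertex of $\sigma$ is at
distance less than $D+1<2D$ from $v$. Hence the composition
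$M\to\{\DD<D\}\to Y$ is linearly homotopic to the inclusion. By
Theorem~\ref{tfin}, $M$ is not essential, a contradiction. Setting
$s=(L-6)/(6\sqrt n)$, we conclude that
$\kappa\ge1-(1+s)^{-2}\ge s/(1+s)$. This is (i).

Statement (ii) follows from Lemma~\ref{lsimplex} and Theorem~\ref{tequi},
applied to the universal cover.

Finally, take a singular cycle with $N$ distinct simplices and glue them
along their common faces. Some component carries a class with nonzero
image in $H_n(B\Gamma;G)$. Replace $\Gamma$ by the image of the
fundamental group of that component, and let $X$ be the corresponding
regular cover. At most $(n+1)N$ corners meet at a vertex of $X$, so
$(n+1)N\ge n^{n/2}$.
\end{proof}

\section{Preliminary definitions}

This section and the next apply to both Theorem~\ref{tfin}, where we take
$\Gamma$ trivial, and Theorem~\ref{tequi}. In the second case $\Gamma$ is
finitely generated, and we let $d$ be the path distance of a connected,
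locally finite, invariant graph on $V$. Balls in $V$ and in $X$ then grow
at most exponentially.

Assume $\Theta<1$. Fix $c_1\in(\Theta^{2/n},1)$ and $\eps\in(0,1)$ with
\begin{equation}\label{cone}
\tfrac n2\log c_1>\log\Theta+6\eps .
\end{equation}

\subsection{Smoothing the partition}
Let $T$ be the symmetric stochastic matrix on $V$ with off-diagonal
entries $\vartheta e^{-\lambda d(v,w)}$. Here $\lambda$ exceeds the growth
rate of $V$ and $\vartheta>0$ is small. We replace $q$ by $qT$.

Condition \eqref{fisher} persists, because $\Var_{qT}(u)\ge\Var_q(Tu)$.
The entropy increases by at most the largest entropy of a row of $T$, and
the columns of $T$ sum to $1$. So for small $\vartheta$ the new density is
at most $e^\eps\Theta$. The ratios $T(w,v)/T(w',v)$ are bounded when
$d(w,w')$ is bounded. Consequently, in affine coordinates on each simplex,
\begin{equation}\label{loglip}
|\partial q_v|+|\partial^2q_v|\le{\rm const}\cdot q_v
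\qquad\text{uniformly in $v$.}
\end{equation}
The new $q(x)$ has uniformly exponential tails. In the case of
Theorem~\ref{tfin} it is as close as we wish to the old one, and we may
assume
\begin{equation}\label{small}
\DD(q(x))<1+\eps,\qquad \Var_{q(x)}(u)\le\frac{1+\eps}4
\quad\text{for $1$-Lipschitz $u$.}
\end{equation}

\subsection{Entropy and covariance}
For a probability measure $\nu$ on $X$, put $m=m(\nu)=\int q\,d\nu$. Let
$\PP$ be the convex set of those $\nu$ for which $m$ has finite second
moment, with the weak topology. Define
\[
C_\nu(u)=\int(q\cdot u)^2\,d\nu-(m\cdot u)^2 .
\]
We identify $C_\nu$ and $\Var_m$ with nonnegative trace class operators on
$\ell^2(V)$. They are norm continuous in $\nu$, and
\begin{equation}\label{total}
\Var_m=C_\nu+\int\Var_{q(x)}\,d\nu(x).
\end{equation}

Let $\mu\ge\vol_g$ be an invariant measure with bounded density, to be
chosen in the next section. Put $h(\nu)=-\int f\log f\,d\mu$ if
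$\nu=f\mu$, and $h(\nu)=-\infty$ otherwise. Set
\[
\Lambda(\nu)=h(\nu)+\int\Ent(q)\,d\nu-\Ent(m).
\]
Jensen's inequality gives
\begin{equation}\label{jensen}
\Lambda(\nu)=\sum_v\int fq_v\log\frac{m_ve^{\Ent(q)}}f\,d\mu
\le\log\sup_v\int q_ve^{\Ent(q)}\,d\mu .
\end{equation}

\subsection{Segments}
Let $\xi$ be the difference of two measures of finite entropy, and let
$\nu$ be an interior point of the segment joining them. Write
\[
\|\xi\|_\nu^2=\int\Bigl(\frac{d\xi}{d\nu}\Bigr)^2d\nu,\qquad
\hat\xi=\int q\,d\xi .
\]
The function $h$ is continuous on the segment, and its second derivative
at $\nu$ is $-\|\xi\|_\nu^2$. By Cauchy--Schwarz, the total variation of
$\xi$ is at most $\|\xi\|_\nu$, and
\begin{equation}\label{cr}
(\hat\xi\cdot u)^2\le C_\nu(u)\,\|\xi\|_\nu^2,\qquad
\sum_v\frac{\hat\xi_v^2}{m_v}\le\|\xi\|_\nu^2 .
\end{equation}

\section{Approximation by Gaussian measures}

\begin{lemma}\label{lgauss}
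The measure $\mu$ can be chosen so that
\begin{equation}\label{cap}
\Lambda\le\tfrac n2\log(2\pi e)+\log\Theta+2\eps\qquad\text{on $\PP$,}
\end{equation}
and so that the following holds. For all small $c_0>0$ there is a
continuous equivariant map $x\mapsto\nu_x$ from $X$ to $\PP$ with
\begin{equation}\label{init}
C_{\nu_x}\le c_0\Var_{m(\nu_x)},\qquad
\Lambda(\nu_x)\ge\tfrac n2\log(2\pi ec_0)-\eps .
\end{equation}
The support of $\nu_x$ shrinks to $x$ uniformly as $c_0\to0$.
\end{lemma}

\begin{proof}
Let $\dist$ be the length metric on $X$ made of standard simplices. By
\eqref{loglip} there is $L_0$ such that
$|q_v(y)-q_v(x)|\le L_0\dist(x,y)\,q_v(x)$ for nearby points. Let
$r=\sqrt{c_0}/(2L_0)$, and let $\beta_x$ be the probability measure
proportional to $(r-\dist(x,\cdot))_+\vol_g$. Its density with respect to
$\vol_g$ is at most a constant times $r^{-n}$. Hence there is $K\ge1$,
independent of $c_0$, such that the entropy of $\beta_x$ relative to
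$K\vol_g$ is at least $\frac n2\log(2\pi ec_0)$.

Let $\mu=K\vol_g$ on an invariant open neighbourhood $W$ of the
$(n-1)$-skeleton, and $\mu=\vol_g$ elsewhere. If $W$ is thin enough,
\eqref{jensen} gives \eqref{cap}. Choose a continuous invariant
$a:X\to[0,1]$ which vanishes near the skeleton and equals $1$ near
$X\setminus W$. Choose $\theta\in(0,\frac12)$ with
$\frac n2\log(1-\theta)>-\eps/2$.

For $x$ in the support of $a$, let $\gamma_x$ be the Gaussian measure, in
the affine coordinates of the simplex, with centre $x$ and covariance
$(1-\theta)c_0g_x^{-1}$, conditioned on the $g_x$-ball of radius
$c_0^{1/4}$. Put
\[
\nu_x=a(x)\gamma_x+(1-a(x))\beta_x .
\]
Since $h$ is concave and $\mu\ge\vol_g$, we have
$h(\nu_x)\ge\frac n2\log(2\pi e(1-\theta)c_0)-o(1)$. Here and below, errors
are uniform as $c_0\to0$. On the support of $\nu_x$ we have
$q_v(y)=(1+o(1))q_v(x)$ for all $v$. Therefore
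\[
\Ent(m(\nu_x))-\int\Ent(q)\,d\nu_x
=\sum_v\int q_v\log\frac{q_v}{m_v(\nu_x)}\,d\nu_x=o(1),
\]
and the second inequality in \eqref{init} follows. For the same reason,
$\Var_{m(\nu_x)}\ge(1-o(1))\Var_{q(x)}$.

To prove the first inequality, subtract a constant from $u$ so that
$q(x)\cdot u=0$. Write $\sigma^2=\Var_{q(x)}(u)$, and note that
$\sum q_v(x)|u_v|\le\sigma$. Then
$\int(q\cdot u)^2d\beta_x\le L_0^2r^2\sigma^2=c_0\sigma^2/4$. Taylor's
formula, with \eqref{loglip} and \eqref{fisher}, gives
$\int(q\cdot u)^2d\gamma_x\le(1-\theta+o(1))c_0\sigma^2$. Thus
$C_{\nu_x}(u)\le(1-\theta+o(1))c_0\sigma^2$, which suffices.
\end{proof}

Fix such a $c_0<c_1$. Then fix $\delta\in(0,1)$ with
$\delta|\log c_0|\le2\eps$.

\section{Definition of $F$}\label{sF}

From here through Section~\ref{sproof}, $X$ and $V$ are as in
Theorem~\ref{tfin}, so that $\PP$ is compact. By \eqref{small} we may
assume $\DD(m(\nu_x))\le1+\eps$. For $\eta\in(0,1)$ put
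\[
\Ent_\eta(m)=\sum_v\bigl[\eta\log\eta-(m_v+\eta)\log(m_v+\eta)\bigr],
\qquad \Lambda_\eta=\Lambda+\Ent(m)-\Ent_\eta(m).
\]
We have
\begin{equation}\label{eta}
\Ent(m)-\Ent_\eta(m)=\sum_v\Bigl[m_v\log\Bigl(1+\frac\eta{m_v}\Bigr)
+\eta\log\Bigl(1+\frac{m_v}\eta\Bigr)\Bigr]\ge0 .
\end{equation}
Take $\eta$ so small that \eqref{eta} is at most $\eps$ for all $m$, and
so that the next lemma holds. In it, $d$ is regarded as a symmetric matrix.

\begin{lemma}\label{lhs}
For $\eta$ small, if $c\le c_1$ and $C_\nu\le c(\Var_m+\eta)$, then
\[
\|C_\nu^{1/2}\,d\,C_\nu^{1/2}\|_{HS}\le\frac{(1+\eps)\,c}{2\sqrt{1-c}} .
\]
\end{lemma}

\begin{proof}
Let $d_v=d(v,\cdot)$. By \eqref{total} and \eqref{small},
\[
(1-c)\Var_m(d_v)\le(1+\eps)/4+O(\eta).
\]
The expression $\tr(dPdQ)$ is monotone in the nonnegative matrices $P$ and
$Q$, and $\Var_m\le\diag(m)$. Hence
\[
\tr(dC_\nu dC_\nu)\le c^2\Bigl(\sum_vm_v\Var_m(d_v)+O(\eta)\Bigr)
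\le c^2\,\frac{1+\eps+O(\eta)}{4(1-c)} .\qedhere
\]
\end{proof}

For $(\nu,c)\in\PP\times[c_0,c_1]$ define
\[
A=\frac{C_\nu}c-\Var_m-\frac\eta2,\qquad E=\DD(m)-(1+\eps)R(c),
\]
\begin{equation}\label{F}
F(\nu,c)=\frac{n-\delta}2\log c+\frac n2\log(2\pi e)
+\tr\psi(A)+\psi(E)-\Lambda_\eta(\nu).
\end{equation}
Here $\psi:\R\to[0,\infty)$ is smooth, convex and zero on $(-\infty,0]$.
The function $F$ is the sum of $-h$ and a continuous function. So it is
lower semicontinuous, and the sets $L_a=\{F\le a\}$ are compact. The
derivative $\partial_cF$ does not involve $h$ and is continuous everywhere.

Put $a_0=3\eps$ and $a_1=3\eps+\frac n2\log(c_1/c_0)$. At the points
$(\nu_x,c)$ both terms containing $\psi$ vanish. By \eqref{init},
\begin{equation}\label{homotopy}
(\nu_x,c_0)\in L_{a_0},\qquad (\nu_x,c)\in L_{a_1}\quad
\text{for all $c\in[c_0,c_1]$.}
\end{equation}
By \eqref{cap}, on $L_{a_1}$ the terms containing $\psi$ are bounded by a
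number independent of $\psi$. Choose $\psi$ to exceed that number at
$\min(\eta/2,\eps)$. Then
\begin{equation}\label{bounds}
C_\nu\le c(\Var_m+\eta),\qquad E\le\eps\qquad\text{on $L_{a_1}$.}
\end{equation}
Finally, let $B=L_{a_1}\cap\{c=c_1\}$. On $B$ we have
$F\ge\frac n2\log c_1-\log\Theta-3\eps$. So \eqref{cone} gives
\begin{equation}\label{disjoint}
L_{a_0}\cap B=\emptyset .
\end{equation}

\section{Second variation}

A \emph{box} is a compact set $U\times J\subset\PP\times[c_0,c_1]$, with
$U$ convex and $J$ an interval.

\begin{proposition}\label{plocal}
Every point of $L_{a_1}$ has a box neighbourhood on which, for some
$\theta>0$, one of the following holds.
\begin{itemize}
\item[(a)] $\partial_cF\le-\theta$.
\item[(b)] There is a continuous affine map $\ell:U\to\R^{n-1}$ such that
$F+\theta h$ is convex on every segment of finite entropy measures along
which $c$ and $\ell$ are constant.
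\end{itemize}
\end{proposition}

\begin{proof}
If $\partial_cF<0$ at the point, (a) holds by continuity. Suppose that
$\partial_cF\ge0$. With $\alpha=c^{-1}\tr(\psi'(A)C_\nu)$ and $b=\psi'(E)$,
this says
\begin{equation}\label{budget}
\alpha+(1+\eps)\,b\,c\,R'(c)\le\frac{n-\delta}2 .
\end{equation}

Along a segment with direction $\xi$ and fixed $c$, we have
\[
A''=-2\Bigl(\frac1c-1\Bigr)\hat\xi\otimes\hat\xi,\qquad
E''=2\langle d\hat\xi,\hat\xi\rangle,\qquad
\Ent_\eta''=-\sum_v\frac{\hat\xi_v^2}{m_v+\eta}.
\]
The functions $\psi$ and $\tr\psi$ are convex, so they lie above their
tangents. At each interior point of the segment, $F$ therefore has a lower
support function with second derivative
\begin{equation}\label{second}
\|\xi\|_\nu^2-\langle Q\hat\xi,\hat\xi\rangle,
\end{equation}
where
\[
Q=\diag\Bigl(\frac1{m+\eta}\Bigr)+2\Bigl(\frac1c-1\Bigr)\psi'(A)-2b\,d .
\]

At the given point we estimate the sum of the $n$ largest eigenvalues of
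$C_\nu^{1/2}QC_\nu^{1/2}$, adding zero eigenvalues if $|V|<n$. This sum is
subadditive in $Q$, so we treat the three terms separately.
\begin{itemize}
\item[--] By \eqref{bounds}, $C_\nu\le c\diag(m+\eta)$. The first term
contributes at most $nc$.
\item[--] The second term is nonnegative. It contributes at most its
trace, which is $2(1-c)\alpha$.
\item[--] By Cauchy--Schwarz and Lemma~\ref{lhs}, the third term
contributes at most
\[
2b\sqrt n\,\frac{(1+\eps)c}{2\sqrt{1-c}}=2(1-c)(1+\eps)\,b\,c\,R'(c).
\]
\end{itemize}
By \eqref{budget}, the total is at most $nc+(1-c)(n-\delta)$. Hence the
$n$-th largest eigenvalue is at most $1-3\theta$, where
$\theta=\delta(1-c_1)/(3n)$.

Let $\bar C$ and $\bar Q$ be the values of $C_\nu$ and $Q$ at the point,
each increased by a small positive multiple of the identity. If the
multiple is small, the spectral projection $\Pi$ of
$\bar C^{1/2}\bar Q\bar C^{1/2}$ for the interval $(1-2\theta,\infty)$ has
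rank at most $n-1$. Put $\ell(\nu)=\Pi\bar C^{-1/2}m(\nu)$. On a small box
we have $C_\nu\le\bar C$ and $Q\le\bar Q$. If $\ell$ is constant in the
direction $\xi$, then by \eqref{cr}
\[
\langle Q\hat\xi,\hat\xi\rangle\le
(1-2\theta)\,|\bar C^{-1/2}\hat\xi|^2\le(1-2\theta)\|\xi\|_\nu^2 .
\]
Thus \eqref{second} is at least $2\theta\|\xi\|_\nu^2$, and (b) follows.
\end{proof}

\section{Bumping principle}

Cohomology is \v Cech cohomology, with coefficients in an arbitrary
abelian group. The facts that we need are listed in the appendix.

\begin{proposition}\label{pbump}
$H^j(L_{a_1},L_{a_0}\cup B)=0$ for $j>n$.
\end{proposition}

\begin{proof}
Call a function \emph{cylindrical} if it is a smooth function of $c$ and
of finitely many integrals $\int\varphi\,d\nu$, with $\varphi$ continuous
and compactly supported. Such a function has bounded derivative in $c$.
Its second derivative along a segment is bounded by a constant times
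$\|\xi\|_\nu^2$.

Cover $L_{a_1}$ by the interiors of finitely many boxes
$U_k\times J_k$, $1\le k\le N$, given by Proposition~\ref{plocal}. Choose
cylindrical functions $\zeta_k\ge0$ supported in these interiors, whose
sum is at most $1$ and equals $1$ on $L_{a_1}$. Put
\[
F_k=F-s(\zeta_1+\dots+\zeta_k).
\]
There is $s_0>0$ such that, for $0<s\le s_0$, every $F_k$ is strictly
decreasing in $c$ on the boxes of type (a), and convex on the fibres of
$(c,\ell)$ on the boxes of type (b). These statements refer to the set
where $F$ is finite.

Fix such an $s$, and a level $a$ with $a+s\le a_1$. The compact sets
$Y_k=\{F_k\le a\}$ increase from $Y_0=L_a$ to $Y_N=L_{a+s}$. We have
\[
H^j(Y_k\cup B,Y_{k-1}\cup B)=H_c^j(Z_k),\qquad
Z_k=Y_k\setminus(Y_{k-1}\cup B),
\]
and $Z_k$ lies in the $k$-th box. We claim that this group vanishes for
$j>n$.

Suppose that the box has type (a), and project $Z_k$ to $U_k$. A fibre is
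\[
\{c\in J_k:\ c<c_1,\ F_k(\nu,c)\le a<F_{k-1}(\nu,c)\}.
\]
It does not contain the upper endpoint of $J_k$, since there either
$c=c_1$ or $\zeta_k=0$. Both functions are continuous and decreasing in
$c$, so the fibre is empty or a half-open interval. Its compactly
supported cohomology vanishes in all degrees. Hence so does that of $Z_k$.

Suppose that the box has type (b), and map $Z_k$ to $\R^n$ by $(c,\ell)$.
A nonempty fibre has the form $K\setminus K'$, where $K'\subset K$ are
compact and convex and $K'$ may be empty. Its compactly supported
cohomology is $H^*(K,K')$, which vanishes in positive degrees. Hence
$H_c^j(Z_k)=0$ for $j>n$. This proves the claim.

Now divide $[a_0,a_1]$ into steps of length at most $s_0$, and use the
exact sequences of the resulting triples.
\end{proof}

\section{Filling radius inequality}\label{sproof}

\begin{proposition}\label{pzero}
The map $f:X\to L_{a_0}$, $f(x)=(\nu_x,c_0)$, induces zero on $H^n$.
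\end{proposition}

\begin{proof}
By \eqref{disjoint}, $H^n(L_{a_0})=H^n(L_{a_0}\cup B,B)$. By
Proposition~\ref{pbump}, every class in this group extends to
$H^n(L_{a_1},B)$. By \eqref{homotopy}, $f$ is homotopic in $L_{a_1}$ to a
map into $B$. So the class pulls back to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tfin}]
Choose $c_1$ close to $\Theta^{2/n}$, and then $\eps$ small, so that
$(1+\eps)R(c_1)+\eps<D$. By \eqref{bounds}, the map
$(\nu,c)\mapsto m(\nu)$ sends $L_{a_0}$ into the open set $\{\DD<D\}$. If
$\vartheta$ and $c_0$ are small, its composition with $f$ is uniformly
close to the original $q$, and hence homotopic to it in that set. By
Proposition~\ref{pzero}, $q$ induces zero on $H^n$ for all coefficients.
Therefore it induces zero on $H_n(\,\cdot\,;G)$.
\end{proof}

\section{Torsion-free groups}

We now prove the inequality in Theorem~\ref{tequi}. Assuming $\Theta<1$,
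we repeat the argument modulo $\Gamma$. Only two changes in $F$ are
needed: a cruder function $E$, and a small term that restores compactness.
We keep $c_1,\eps,\mu,c_0,\delta$ as chosen before Section~\ref{sF}.

\subsection{The function}
Let $D_0=\sup_x\DD(m(\nu_x))$, and put
\[
k=\frac{2n}{1-c_1},\qquad E=\Bigl(\frac{c_0}c\Bigr)^k\DD(m)-D_0,\qquad
D_*=2(D_0+1)c_0^{-k}.
\]
We work on the set $\{\DD(m)<D_*\}$. The constants $K_i$ below depend only
on the data fixed so far.

For each $m$ in this set there is $o\in V$ with
$\sum_vm_vd(o,v)\le\DD(m)$. The ball $B(o,4D_*)$ then has mass at least
$3/4$. Let $\chi\ge0$ be smooth, zero on $[0,0.6]$ and equal to $1$ on
$[0.7,1]$. Let $w_o(m)$ be the weights proportional to
$\chi(m(B(o,4D_*)))$ and with sum $1$. Points of nonzero weight are at
mutual distance at most $8D_*$, so their number is bounded. Set
\[
M_o(m)=\sum_vm_v\,d(o,v)^2,\qquad S(m)=\sum_ow_o(m)M_o(m).
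\]
Near a measure with $w_o>0$ we can write
\begin{equation}\label{S}
S=M_o+\sum_{o'}w_{o'}\,(M_{o'}-M_o).
\end{equation}
The function $d(o',\cdot)^2-d(o,\cdot)^2$ grows at most linearly. Hence
$|M_{o'}-M_o|\le K_1$, and by \eqref{cr} the derivative of $M_{o'}-M_o$ in
the direction $\xi$ is at most $K_1\sqrt{1+M_o}\,\|\xi\|_\nu$. The weights
are smooth functions of bounded linear functionals, and $M_o$ is linear.
It follows that
\begin{equation}\label{Ssecond}
|S''|\le K_2\sqrt{1+M_o}\;\|\xi\|_\nu^2 .
\end{equation}

Define $F$ by \eqref{F}, with the new $E$ and with an additional term
$\delta'S$. This function is $\Gamma$-invariant. Exponential growth of $V$
gives $\Ent(m)\le K_3$, and we always have $\Ent_\eta\ge-2$. By
\eqref{cap}, $\Lambda_\eta$ is thus bounded above independently of $\eta$.
So $\delta'S\le K_4$ on $L_{a_1}$, whatever $\delta'$, $\eta$ and $\psi$
are. We choose these in the following order.

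First, let $M=K_4/\delta'+K_1$, and take $\delta'>0$ so small that
\begin{equation}\label{dprime}
\delta'\sup_xS(m(\nu_x))\le\eps,\qquad
\delta'K_2\sqrt{1+M}\le\theta=\frac{\delta(1-c_1)}{3n}.
\end{equation}
The sets $\PP_o=\{\nu:M_o(m(\nu))\le M\}$ are convex and compact, and first
moments are uniformly integrable on them. Since growth is at most
exponential, on $\PP_o$ the functions $\DD$, $\Ent$ and $M_{o'}-M_o$ are
continuous, and $h$ is upper semicontinuous. By \eqref{S}, $S$ is lower
semicontinuous there.

Second, take $\eta$ so small that \eqref{eta} is at most $\eps$ on every
$\PP_o$. This is possible by Dini's theorem, since there are finitely many
such sets modulo $\Gamma$.

Third, choose $\psi$ as before. Then \eqref{homotopy}, \eqref{bounds} and
\eqref{disjoint} hold. In particular $\DD\le D_*/2$ on $L_{a_1}$, and the
sets $L_a/\Gamma$ are compact for $a\le a_1$.

The action on $L_{a_1}$ is proper. It is also free: the stabilizer of $m$
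permutes the finite set where $m_v$ is maximal, so it is finite, hence
trivial. This is the only use of the absence of torsion.

\subsection{Second variation}
At a point of $L_{a_1}$ with $w_o>0$, we use boxes with $U\subset\PP_o$.
All nearby points of $L_{a_1}$ lie over $\PP_o$, so such a box still
contains a neighbourhood of the point in $L_{a_1}$. We take $U$ small
enough to lie in $\{\DD<D_*\}$ and to be disjoint from its translates.

We check Proposition~\ref{plocal}. Put
$\beta=\psi'(E)(c_0/c)^k\DD(m)$. The condition $\partial_cF\ge0$ now reads
$\alpha+k\beta\le(n-\delta)/2$. The triangle inequality gives
\[
|d(v,w)-d(o',v)-d(o',w)|\le2\sqrt{d(o',v)\,d(o',w)} .
\]
Choose $o'$ with $\sum m_vd(o',v)\le\DD(m)$. Since $\sum\hat\xi_v=0$,
Cauchy--Schwarz and \eqref{cr} give
$|\DD''|\le4\DD(m)\|\xi\|_\nu^2$. Using also \eqref{Ssecond} and
\eqref{dprime}, we replace \eqref{second} by the lower bound
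\[
(1-4\beta-\theta)\|\xi\|_\nu^2-\langle Q\hat\xi,\hat\xi\rangle,\qquad
Q=\diag\Bigl(\frac1{m+\eta}\Bigr)+2\Bigl(\frac1c-1\Bigr)\psi'(A).
\]
Here $Q$ is a bounded operator on $\ell^2(V)$, norm continuous in
$(\nu,c)$. As before, the $n$-th eigenvalue $\lambda_n$ of the compact
operator $C_\nu^{1/2}QC_\nu^{1/2}$ is at most $c+2(1-c)\alpha/n$. By the
choice of $k$,
\[
\lambda_n+4\beta\le c+\frac{2(1-c)}n(\alpha+k\beta)\le1-3\theta .
\]
Define $\ell$ as before, using the spectral projection for
$(\lambda_n+\theta/2,\infty)$. On a small box, the lower bound above is
then at least $\theta\|\xi\|_\nu^2$ along the fibres of $\ell$. This
proves (b).

\subsection{Conclusion}
The proof of Proposition~\ref{pbump} now applies to the quotients by
$\Gamma$. We use a partition of unity built from locally finite sums of
translates of cylindrical functions. Each difference $Z_k/\Gamma$ is
homeomorphic to a subset of one box, where its fibres are as before. As in
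Proposition~\ref{pzero}, the map $X/\Gamma\to L_{a_0}/\Gamma$ induces zero
on $H^n$.

The map $L_{a_0}\to L_{a_0}/\Gamma$ is a regular covering, and
$x\mapsto\nu_x$ is equivariant. So the classifying map of $X/\Gamma$
factors up to homotopy through $L_{a_0}/\Gamma$. It therefore induces zero
on $H^n$ for all coefficients, and hence on $H_n(\,\cdot\,;G)$. This
proves the inequality in Theorem~\ref{tequi}. \qed

\section{Flat tori and sharpness}

\begin{proof}[Proof of sharpness in Theorem~\ref{tequi}]
Let $X=\R^n$ and $V=\Gamma=s\Z^n$. Let $\phi$ be a radial probability
density whose square root is smooth and compactly supported. Take $q_v(x)$
proportional to $\phi(x-v)$. As $s\to0$, Riemann sums show that the Fisher
metric of $q$ converges uniformly to $J$ times the Euclidean metric, where
$J=\frac1n\int|\nabla\phi|^2/\phi$. They also show that
$s^ne^{\Ent(q)}\to\exp(-\int\phi\log\phi)$ uniformly. Moreover,
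$\int q_v\,dx=s^n$. So we obtain densities converging to
\[
(2\pi e)^{-n/2}J^{n/2}\exp\Bigl(-\int\phi\log\phi\Bigr).
\]
This tends to $1$ along smooth truncations of the standard Gaussian.
\end{proof}

In this example, Theorem~\ref{tequi} reduces to Stam's inequality.

\begin{proof}[Proof of Proposition~\ref{popt}]
Let $V$ be a maximal $1$-separated set in a cubical flat torus of side at
least $100$, and let $\tau=4n$. Take independent standard exponential
variables $e_v$, each conditioned on $|\log e_v|\le\tau$. Put
$a_v(x)=\exp(-\tau|x-v|^2)$. Let the cell of $v$ be the set where
$e_v/a_v(x)$ is minimal. These cells form a power diagram, which is almost
surely generic and hence dual to a triangulation. The cell of $v$ lies in
$B(v,\sqrt3)$. So edges have length less than $4$, and noncontractible edge
loops are long when the torus is large.

Let $N_v$ be the number of vertices in $B(v,2)$ of the diagram formed by
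the points of $V\cap B(v,4)$ alone. Then $v$ lies in at most $N_v$ facets.
There are at most $9^n$ such points, and their joint conditioning has
probability at least $1-2\cdot9^ne^{-\tau}\ge\frac12$. So, at the cost of
a factor $2$, we may estimate the expectation of $N_v$ without
conditioning.

The points $w_0,\dots,w_n$ meet at $x$ when $e_{w_i}=t\,a_{w_i}(x)$ for
some $t>0$ and $e_w\ge t\,a_w(x)$ for all other $w$. Change variables from
$(e_{w_i})$ to $(t,x)$ and integrate in $t$. The resulting density in $x$
is
\[
n!\,\bigl|\det\bigl(2\tau(w_i-w_0)\bigr)_{i=1}^n\bigr|\,
\prod_{i=0}^n\frac{a_{w_i}(x)}{\sum_wa_w(x)} .
\]
The determinant is at most $(16\tau)^n$, and the sum of the products over
all $(n+1)$-element sets is at most $1/(n+1)!$. The ball $B(v,2)$ has
volume at most $2^n(2\pi e/n)^{n/2}$. Hence the expectation of $N_v$ is at
most $N=2(128n)^n(2\pi e/n)^{n/2}$.

By Markov's inequality, the event $N_v>3\cdot17^nN$ has probability at
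most $17^{-n}/3$. It is independent of the family of such events at points
farther than $8$ from $v$, and fewer than $17^n$ other points remain. By
the Lov\'asz local lemma, with positive probability none of these events
occurs.
\end{proof}

\begin{remark}
The condition $\Theta<1$ is a form of positive scalar curvature. On the
universal cover of a closed manifold with metric $g_0$, consider the
normalized kernel $e^{-\dist(x,y)^2/2t}$, cut off inside the injectivity
radius. Expansion in normal coordinates gives the entropy
$\frac n2\log(2\pi et)-\frac t3{\rm Scal}+o(t)$ and the Fisher metric
$t^{-1}g_0-\frac13{\rm Ric}+o(1)$. The integral of the kernel in $x$ is
$1+o(t)$. Integrating in $y$ over the lifts of small cells of equal
volume, we obtain a partition of unity with
$\Theta\le1-\frac t2\min{\rm Scal}+o(t)$. Thus Theorem~\ref{tequi} contains
the fact that closed aspherical manifolds admit no metric of positive
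scalar curvature, proved in \cite{O1}. The sharp constant is indispensable
for this deduction.
\end{remark}

\section{Appendix}

We collect the standard facts used above.

\subsection*{Cohomology}
For a compact metrizable pair, $H^j(K,K')=H_c^j(K\setminus K')$. For a
continuous map $\pi:Z\to Y$ of locally compact spaces, there is a spectral
sequence
\[
H_c^i(Y;R^j\pi_!G)\Longrightarrow H_c^{i+j}(Z;G),
\]
and the stalk of $R^j\pi_!G$ at $y$ is $H_c^j(\pi^{-1}(y);G)$. Every sheaf
on $\R^n$ has $H_c^i=0$ for $i>n$. See \cite[Chapter~III]{Iv}.

On CW complexes and on open subsets of a simplex, \v Cech and singular
cohomology agree. There is also a natural isomorphism
\[
H^n(\,\cdot\,;{\rm Hom}(G,\mathbb Q/\Z))=
{\rm Hom}(H_n(\,\cdot\,;G),\mathbb Q/\Z).
\]
So a map between such spaces that vanishes on $H^n$ for all coefficients
vanishes on $H_n(\,\cdot\,;G)$.

\subsection*{Convexity}
Let $\psi$ be smooth, convex and zero on $(-\infty,0]$. Consider
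self-adjoint operators $A$ such that $A+\eta/2$ is compact. Then $\psi(A)$
has locally bounded finite rank. The function $\tr\psi(A)$ is convex and
continuously differentiable, with gradient $\psi'(A)$.

A continuous function on an interval is convex if at each interior point
it has a $C^2$ lower support function with nonnegative second derivative.

\subsection*{The local lemma}
Consider finitely many events, each of probability at most $P$ and each
independent of the family of all but at most $N$ of the others. If
$eP(N+1)\le1$, then with positive probability none occurs
\cite[Chapter~5]{AS}.

\end{document}
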